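\documentclass[a4paper,11pt,leqno]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}

\newtheorem{theo}{Theorem}
\newtheorem{pro}{Proposition}[section]
\newtheorem{lem}[pro]{Lemma}
\newtheorem{coro}[pro]{Corollary}
\newtheorem{remark}[pro]{Remark}
\numberwithin{equation}{section}

\def\mz{\mathbb Z}
\def\P{\mathbb P}
\def\E{\mathbb E}
\def\ep{\varepsilon}
\def\V{\mathcal V}
\def\R{\mathcal R}
\def\osc{\operatorname{osc}}
\def\Var{\operatorname{Var}}

\title{1D Lattice Log Gases and Commensurability:\\ Crystallization at Positive Temperature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the one-dimensional log gas with particles confined to a lattice, at inverse temperature $\beta$ and density $\rho$. We show that it crystallizes at positive temperature, with a melting point governed by the denominator of $\rho$.

If $\rho=p/q$ and $\beta\ge Cq^2$, with $C$ universal, the gas breaks translation symmetry and has bounded charge fluctuations. If $\beta<2q^2$ it has no Bragg peak and its charge fluctuations grow logarithmically. The threshold $2q^2$ is optimal once a finite-range repulsion is allowed.

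At irrational densities there is no crystal at any temperature. At Diophantine densities we prove, for every $\beta$, that the number variance is asymptotic to that of the continuous log gas.
\end{abstract}

\section{Introduction}

Sandier and Serfaty proved in \cite{ss} that the one-dimensional log gas approaches a lattice as the temperature tends to zero. At a fixed positive temperature this order is lost at large distances: the number of points in an interval of length $r$ has Gaussian fluctuations of variance $\frac{2}{\pi^2\beta}\log r$ \cite{killip,kvv}, and the free energy has a unique minimizer \cite{ehl}. Repulsions of longer range do produce order at positive temperature \cite{bl,pei}, so the logarithm is a borderline case.

In this paper we show that the logarithm also produces a crystal when the symmetry to be broken is discrete. We consider the law
\begin{equation}\label{loi}
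\P(\eta)=\frac1Z\,e^{-\beta H(\eta)},\qquad \eta\in\{0,1\}^{\mz/M\mz},\quad \sum_i\eta_i=N,
\end{equation}
where
\begin{equation}
H(\eta)=\sum_{1\le i<j\le M}\eta_i\eta_j\Big(-\log\Big|2\sin\frac{\pi(i-j)}M\Big|+\sum_{n\in\mz}U(|i-j+nM|)\Big).
\end{equation}
The main case is $U=0$, which is the circular $\beta$-ensemble restricted to the $M$-th roots of unity.

Gaudin \cite{gaudin} introduced this model and solved it at $\beta=1,2,4$. Its ground states are the most evenly spaced periodic configurations, by the convexity argument of Hubbard \cite{hubbard} and Pokrovsky--Uimin \cite{pu}. Forrester \cite{forrester} discussed conjectural phase diagrams for log gases on lattices and in periodic potentials. The partition function also gives the R\'enyi--Shannon entropies of free fermions. In that context St\'ephan, Misguich and Pasquier \cite{smp} predicted a transition which, in our notation, takes place at $\beta=2q^2$ when the density is $p/q$. The Gaussian fluctuations proved by Borodin, Gorin and Guionnet \cite{bgg} concern a different discretization, built from Gamma functions, whose loop equations are not available for \eqref{loi} at general $\beta$.

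The closest rigorous results concern spin chains with inverse-square couplings. For the Ising chain these are the transition of Fr\"ohlich--Spencer \cite{fs} and the sharp thresholds of \cite{accn,in}. For the discrete Gaussian chain they are localization at low temperature \cite{fz} and the Gaussian limit at high temperature \cite{garban}. In those models the ground states are constant. Here they have period $q$, and the elementary defects carry charge $1/q$. We are not aware of an earlier proof of a phase transition for \eqref{loi}. We obtain:
\begin{itemize}
\item crystallization at density $p/q$ for $\beta\ge Cq^2$, with $C$ independent of $p$ and $q$, and for every $\beta>2q^2$ if $U$ is a strong enough finite-range repulsion, cf.\ Theorem~\ref{th1};
\item absence of crystallization for $\beta<2q^2$, and for all $\beta$ at irrational densities, cf.\ Theorem~\ref{th2};
\item the exact asymptotics of the number variance at Diophantine densities, for all $\beta$, cf.\ Theorem~\ref{th3}.
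\end{itemize}

All three proofs use the same operation: translating a long portion of the configuration creates or removes a fractional charge at each of its ends. For Theorem~\ref{th1} we combine it with a multiscale Peierls argument in the spirit of \cite{fs}, with defects erased scale by scale as in \cite{bh}. For Theorem~\ref{th2} we combine it with the energy-entropy argument of Thouless \cite{thouless,sisok}. For Theorem~\ref{th3} we use very small charges and a second moment computation, which takes the place of the changes of variables available in the continuum.

\subsection{The height function and our assumptions}

We assume that $U:\{1,2,\dots\}\to[0,\infty)$ is convex and finitely supported. We write $\rho_M=N/M$ and extend $\eta$ periodically to $\mz$. The \emph{height function} is the $M$-periodic function defined, up to a constant, by $h_i-h_{i-1}=\eta_i-\rho_M$. The \emph{number variance} is
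$$\V(r)=\Var(\eta_1+\dots+\eta_r)=\E(h_r-h_0)^2 .$$
We set $J(1)=1$ and
$$J(d)=-\log(1-d^{-2})+U(d+1)-2U(d)+U(d-1),\qquad d\ge2,$$
so that $J(d)\ge d^{-2}$. Sums over pairs $i<j$ of integers are always taken modulo translations by $M$. The following lemma is proved in the appendix.

\begin{lem}[Splitting formula]\label{split}
Up to an additive constant,
\begin{equation}\label{quad}
H=\frac12\sum_{i<j}J(j-i)(h_j-h_i)^2=:\frac12\langle h,Ah\rangle .
\end{equation}
If $\rho_M=p/q$ in lowest terms and $l=qh$, then up to another constant
\begin{equation}\label{ff}
H=\frac12\sum_{i<j}J(j-i)\,\psi(l_j-l_i),\qquad
\psi(x)=\begin{cases}(x/q)^2&\text{if }q\mid x,\\ \lfloor |x|/q\rfloor(\lfloor |x|/q\rfloor+1)&\text{otherwise.}\end{cases}
\end{equation}
\end{lem}

For an interval $I$ we let $\Phi_I=\langle h,A\mathbf 1_I\rangle$. This is the difference of the electrostatic potential between the two ends of $I$. Counting the pairs with exactly one point in $I$ gives
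\begin{equation}\label{self}
\langle \mathbf 1_I,A\mathbf 1_I\rangle=2\log|I|+O(1),\qquad 1\le|I|\le M/2 .
\end{equation}

\subsection{Ground states and Bragg peaks}

When $\rho_M=p/q$ we normalize $l$ so that $l_i\equiv-pi \pmod q$. For $\theta\in\mz$ let $g^\theta$ be the unique such function with values in $[\theta,\theta+q-1]$. We call it the \emph{ground state of phase $\theta$}. Since $\psi\ge0$ and $\psi(x)=0$ exactly when $|x|<q$, these functions minimize $H$. They correspond to $q$ distinct configurations, of period $q$, which are translates of one another.

A stationary process on $\{0,1\}^\mz$ has a \emph{Bragg peak} if, for some local function $f$ and some $\omega\notin2\pi\mz$, the limit
\begin{equation}\label{bragg}
\mathfrak a=\lim_{L\to\infty}\frac1L\sum_{x=1}^Le^{i\omega x}f(\eta_{x+\cdot})
\end{equation}
is nonzero with positive probability. By the ergodic theorem the limit exists almost surely, and the averages over $[-L,-1]$ have the same limit.

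\subsection{Main results}

\begin{theo}[Crystallization]\label{th1}
For every $b>2$ and $\delta>0$ there exists $\Lambda$, depending only on $b$ and $\delta$, such that the following holds. Let $\rho_M=p/q\in(0,1)$ in lowest terms, $M\ge4q$, and $U(d)=\lambda(2q-d)_+^2$ with $\lambda\ge0$. Assume
$$\beta\ge bq^2\qquad\text{and}\qquad\beta(q^{-2}+\lambda)\ge\Lambda .$$
Then $\V(r)\le2$ for all $r$. Moreover, given any two intervals of $q$ sites, with probability at least $1-\delta$ there is a single ground state which agrees with $\eta$ on both.
\end{theo}

In particular, for $\delta<1/2$, every limit of $\P$ as $M\to\infty$ has a Bragg peak. To see it, take $\omega=-2\pi p/q$, and let $f=e^{2\pi i\theta/q}$ if $\eta$ agrees with $g^\theta$ on $\{1,\dots,q\}$ and $f=0$ otherwise. Then $\E|\mathfrak a|^2\ge1-2\delta$.

\begin{theo}[Melting]\label{th2}
Let $\rho_M\to\rho\in(0,1)$. Assume that $\rho$ is irrational, or that $\rho=p/q$ in lowest terms and $\beta<2q^2$. Then there are $c,C,r_0>0$ such that for $M$ large and $r_0\le r\le M/10$,
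$$c\log r\le\frac1r\sum_{t=1}^r\V(t)\le C\log r .$$
Moreover no limit point of $\P$ has a Bragg peak.
\end{theo}

Let $\beta_c(\rho,U)$ be the infimum of the $\beta$ for which $\V(r)$ is bounded uniformly in $r$ and $M$. Here $N=\lfloor\rho M\rfloor$, and $M$ is a multiple of $q$ if $\rho=p/q$. The two theorems give the following.

\begin{coro}
There is a universal constant $C$ such that
$$2q^2\le\beta_c(p/q,0)\le Cq^2,\qquad \inf_U\beta_c(p/q,U)=2q^2,$$
and $\beta_c(\rho,U)=\infty$ for every irrational $\rho$ and every $U$.
\end{coro}

Recall that $\rho$ is \emph{Diophantine} if there are $c,\tau>0$ such that $|\rho-p/q|\ge cq^{-\tau}$ for all rationals $p/q$. Almost every $\rho$ is Diophantine. At these densities the lattice has no effect on the leading order of the fluctuations, however low the temperature.

\begin{theo}[Incommensurate densities]\label{th3}
Let $\rho\in(0,1)$ be Diophantine, $N=\lfloor\rho M\rfloor$ and $\beta>0$. As $r\to\infty$, uniformly in $M\ge2r$,
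$$\V(r)\sim\frac{2}{\pi^2\beta}\log r,$$
and $\Phi_{(0,r]}/\sqrt{\log r}$ converges in law to a centered Gaussian of variance $2/\beta$.
\end{theo}

\begin{remark}
For $U=0$ the prediction of \cite{smp} is $\beta_c=2q^2$. We prove the lower bound with this constant, but the upper bound only up to a universal factor. We also do not identify the coefficient of $\log r$ in Theorem~\ref{th2} at rational or Liouville densities.
\end{remark}

The paper is organized as follows. Section~\ref{sec2} proves Theorem~\ref{th1}. Section~\ref{sec3} contains upper bounds on the fluctuations, valid at all densities and temperatures. Theorems~\ref{th2} and~\ref{th3} are proved in Sections~\ref{sec4} and~\ref{sec5}. The appendix contains Lemma~\ref{split} and two energy computations.

\section{Crystallization}\label{sec2}

In this section $M=Kq$, and constants do not depend on $p,q,\lambda,K$ or $\beta$. We identify configurations with functions $l$ modulo $q\mz$.

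\subsection{Preliminaries: defects and contours}

Let $B_u=\{uq,\dots,uq+q-1\}$ be the \emph{block} of index $u\in\mz$. On each block $l$ takes every residue modulo $q$ exactly once. Hence
$$w_u:=\max_{B_u\cup B_{u+1}}l-\min_{B_u\cup B_{u+1}}l-(q-1)\ge0,$$
with equality if and only if $l$ is a ground state on these two blocks. We call $u$ a \emph{defect} if $w_u>0$. For a set $\Gamma$ of defects we write $\|\Gamma\|=\sum_{u\in\Gamma}w_u$. For periodic sets, cardinalities and sums refer to one period.

\begin{lem}\label{block}
\begin{itemize}
\item[i)] The sum of $\psi(l_j-l_i)$ over the pairs in $B_u\cup B_{u+1}$ is at least $w_u/2$.
\item[ii)] Given $w_u$, there are at most $q2^{w_u}$ choices for $l$ on $B_u$, and then at most $4^{w_u}$ choices on $B_{u+1}$.
\item[iii)] The minima of $l$ on $B_u$ and on $B_{u+1}$ differ by at most $w_u$, and so do the maxima.
\end{itemize}
\end{lem}

\begin{proof}
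Let $l_-$ and $l_+$ be the extreme values on the two blocks. Let $1+e_c$ be the number of integers of $[l_-,l_+]$ in the residue class $c$, so that $\sum_ce_c=w_u$. If $l_i\equiv c$ then
$$\psi(l_i-l_-)+\psi(l_+-l_i)\ge\Big\lfloor\frac{l_i-l_-}q\Big\rfloor+\Big\lfloor\frac{l_+-l_i}q\Big\rfloor=e_c .$$
Summing over $i\in B_u$ counts each pair at most twice, which gives i). Once $l_-$ is fixed, a block has at most $\prod_c(1+e_c)\le2^{w_u}$ possible values. There are $q$ choices for $l_-$ modulo $q$. The minimum on either block lies in $[l_-,l_-+w_u]$, so $l_-$ has at most $w_u+1$ possible values once $l$ is known on $B_u$. This gives ii) and iii), the maxima being treated in the same way.
\end{proof}

Let $Q$ be a large integer, to be chosen in terms of $b$. Set
$$Q_j=32^jQ,\qquad \ell_0=1,\qquad \ell_{j+1}=Q_j\ell_j,$$
and let $k_*$ be the largest $k$ with $\ell_k\le K$. We define configurations $l^{(j)}$ for $j\le k_*$, with defect sets $D_j\subset\mz$, starting from $l^{(0)}=l$. A \emph{$j$-contour} is a nonempty finite set $\Gamma\subset D_j$ such that
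$$\operatorname{diam}\Gamma\le\ell_j,\qquad\|\Gamma\|\le2^j,\qquad\operatorname{dist}(\Gamma,D_j\setminus\Gamma)>\ell_{j+1},$$
and such that $l^{(j)}$ has the same phase $\theta$ on the blocks $\min\Gamma$ and $\max\Gamma+1$. Distinct $j$-contours are more than $\ell_{j+1}$ apart. We obtain $l^{(j+1)}$ by replacing $l^{(j)}$ with $g^\theta$ between these two blocks, for every $j$-contour. This removes the contours from $D_j$ and leaves the other $w_u$ unchanged.

\begin{pro}\label{peierls}
There are $Q$ and $s>1$ depending only on $b$, and $\kappa=\kappa(b,\Lambda)$ tending to $0$ as $\Lambda\to\infty$, such that for all $k\le k_*$ and all nonempty $K$-periodic $G\subset\mz$,
$$\E\big[e^{\|D_k\|}\mathbf 1_{D_k=G}\big]\le\prod_{\mathfrak g}\kappa\min(\mathfrak g,\ell_k)^{-s},$$
where $\mathfrak g$ runs over the distances between consecutive points of $G$.
\end{pro}

\begin{proof}
Fix a configuration $y$ with defect set $G$, and let $l$ satisfy $l^{(k)}=y$.

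\medskip\noindent{\it - Step 1: repairing the configuration.}
If $u<u'$ are consecutive in $G$, we call the blocks $u+1,\dots,u'$ a \emph{gap} of length $u'-u$. A gap is \emph{long} if its length is at least $2$, and $y$ is then a ground state on it. Let $\tau(u)$ be the phase of this ground state if the block $u$ lies in a long gap, and $\tau(u)=*$ otherwise. Call a site \emph{perturbed} if $l_i\ne y_i$. A $j$-contour with $j<k$ is more than $\ell_{j+1}$ away from $G$. Thus perturbed sites lie in long gaps, at least $Q-2$ blocks from their ends.

Let $t(\theta)\in[0,q)$ solve $pt\equiv\theta\pmod q$, so that $g^\theta_i-\theta=g^0_{i+t(\theta)}$. Define
$$l'_{i+t(\theta)}=l_i-\theta\quad\text{if $i$ is perturbed and lies in a gap of phase $\theta$,}\qquad l'=g^0\quad\text{elsewhere}.$$
Then $l'$ is an admissible configuration, and for fixed $y$ the map $l\mapsto l'$ is injective. Moreover $l'$ agrees with $g^0$ on a fixed interval of $2q$ sites near $G$. The translates of this event by $0,\dots,q-1$ are disjoint, so it has probability at most $1/q$. Therefore
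\begin{equation}\label{inj}
\P(l^{(k)}=y)\le\frac1q\max_{l:\,l^{(k)}=y}e^{-\beta(H(l)-H(l'))}.
\end{equation}

\noindent{\it - Step 2: the energy gain.}
Let $\alpha(u)$ be the sum of $2^j$ over the $j<k$ such that $u$ is within distance $3$ of $[\min\Gamma,\max\Gamma]$ for some $j$-contour $\Gamma$. By Lemma~\ref{block} iii), on a block $u$ in a gap of phase $\theta$, the values of $l$ are within $\alpha(u)$ of $[\theta,\theta+q-1]$. The $j$-contours are more than $\ell_{j+1}$ away from each other and from $G$. Hence for $u\in G$ and $t\ge1$,
\begin{equation}\label{sparse}
\sum_{|v-u|\le t}\alpha(v)^4\le C\sum_j16^j\ell_j\frac t{\ell_{j+1}}\le\frac{Ct}Q .
\end{equation}
Let $\mathcal E$ be the sum of $(v-u)^{-2}$ over the pairs of blocks with $v-u\ge2$ which lie in long gaps of different phases. For $u$ in a long gap let $e(u)=\sum_{v:\,\tau(v)\ne\tau(u)}(v-u)^{-2}$. Then $\sum_ue(u)\le2\mathcal E+C|G|$. On each gap, $e$ is the sum of a nonnegative decreasing function and a nonnegative increasing one. Summation by parts and \eqref{sparse} thus give
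\begin{equation}\label{abel}
\sum_u\alpha(u)^4e(u)\le\frac CQ(\mathcal E+|G|).
\end{equation}

We now compare $H(l')$ and $H(l)$ using \eqref{ff}, all of whose terms are nonnegative. A pair contributing to $H(l')$ can be written $(i+t(\theta),j+t(\theta))$, where $i\in B_u$ is perturbed and $\tau(u)=\theta$. Let $j\in B_v$.

If $\tau(v)=\theta$, the pair $(i,j)$ makes the same contribution to $H(l)$, and distinct pairs correspond to distinct pairs.

If $\tau(v)\neq\theta$, then $|v-u|\ge Q-2$ and $J(|j-i|)\le Cq^{-2}(v-u)^{-2}$. Put $\alpha=\alpha(u)+\alpha(v)$. The values of $l'$ at the sites concerned are within $\alpha$ of $[0,q-1]$, and they are distinct within a translated block. So there are at most $2\alpha$ choices of $i$, and for each of them at most $3\alpha$ choices of $j$ with $\psi\ne0$. Each such pair has $\psi\le C\alpha^2$. By \eqref{abel}, these pairs contribute at most $Cq^{-2}Q^{-1}(\mathcal E+|G|)$ in total.

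Two further families of pairs contribute to $H(l)$, and they contain no perturbed site. The first consists of the pairs in $B_u\cup B_{u+1}$ with $u\in G$. Set $\Lambda'=\beta\min_{2\le d<2q}J(d)$, so that $\Lambda'\ge\Lambda/4$ and $\Lambda'\ge\beta/(4q^2)$. Nearest neighbors always have $\psi=0$, and a pair belongs to at most two sets $B_u\cup B_{u+1}$. By Lemma~\ref{block} i) this family contributes at least $\Lambda'\|G\|/8$ to $\beta H(l)$.

For the second family, take blocks $u,v$ counted in $\mathcal E$ with $\alpha(u)=\alpha(v)=0$. They carry different ground states, so they contain two sites at distance exactly $q(v-u)$ with $\psi\ge1$. The pairs of blocks with $\alpha(u)+\alpha(v)>0$ are controlled by \eqref{abel}. Altogether, for $Q$ large,
\begin{equation}\label{gain}
\begin{aligned}
\beta(H(l)-H(l'))&\ge\frac{\Lambda'}8\|G\|+\frac\beta{2q^2}\Big(\mathcal E-\frac CQ(\mathcal E+|G|)\Big)\\
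&\ge\frac\Lambda{64}\|G\|+\frac b2\Big(1-\frac CQ\Big)\mathcal E .
\end{aligned}
\end{equation}

\noindent{\it - Step 3: energy dominates entropy.}
Let $\nu_j$ be the number of gaps longer than $\ell_j$. Then
$$\sum_{\mathfrak g}\log\min(\mathfrak g,\ell_k)\le S:=\sum_{j<k}\nu_j\log Q_j .$$
Let $1\le j<k$. The gaps longer than $\ell_{j+1}$, if there are any, cut $G$ into $\nu_{j+1}$ clusters. The points of $D_j\setminus G$ are more than $\ell_{j+1}$ away from $G$, so each cluster $\Gamma$ is isolated in $D_j$. Since $\Gamma$ was not erased, it is not a $j$-contour. There are three cases.
\begin{itemize}
\item[-] $\|\Gamma\|>2^j$. There are at most $2^{-j}\|G\|$ such clusters.
\item[-] $\|\Gamma\|\le2^j$ and $\operatorname{diam}\Gamma>\ell_j$. Then $\Gamma$ contains a gap longer than $2^{-j}\ell_j\ge\ell_{j-1}$, so there are at most $\nu_{j-1}-\nu_{j+1}$ such clusters.
\item[-] $\operatorname{diam}\Gamma\le\ell_j$ and the phases on the two sides of $\Gamma$ differ. Let $c_j$ be the number of these clusters.
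\end{itemize}
Thus $\nu_j\le c_j+2^{-j}\|G\|+2(\nu_{j-1}-\nu_{j+1})$. We multiply by $\log Q_j$ and sum by parts. Since $\log Q_{j+1}-\log Q_j$ is constant and $\sum_{j<k}\nu_j\le S/\log Q$, we obtain
$$S\le\sum_jc_j\log Q_j+C_Q\|G\|+\frac{CS}{\log Q}.$$
For $\ell_j<t\le\ell_{j+1}$, a cluster of the third type is straddled by at least $t-\ell_j$ pairs of blocks at distance $t$ which are counted in $\mathcal E$. These pairs straddle no other cluster. Hence $\mathcal E\ge\sum_jc_j(\log Q_j-C)$, and
\begin{equation}\label{ent}
\mathcal E\ge\Big(1-\frac C{\log Q}\Big)S-C_Q\|G\| .
\end{equation}

\noindent{\it - Step 4: conclusion.}
Since $b>2$, we can fix $Q$ so that $s:=\frac b2(1-\frac CQ)(1-\frac C{\log Q})>1$. By Lemma~\ref{block} ii), at most $q8^{\|G\|}$ configurations $y$ have defect set $G$ and prescribed $(w_u)_{u\in G}$. Combining \eqref{inj}, \eqref{gain} and \eqref{ent} and summing over the $w_u$ gives the result, with $\kappa=\sum_{w\ge1}e^{(C_b-\Lambda/64)w}$.
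\end{proof}

\subsection{Proof of Theorem~\ref{th1}}

Constants may now depend on $b$. Let $\zeta=\sum_{t\ge1}t^{-s}$ and take $\Lambda$ so large that $\kappa\zeta\le1/2$. We sum Proposition~\ref{peierls} over $G$.

If $G$ has a gap of length at least $\ell_k$, we cut it at all such gaps into chains. A chain is determined by its first point and its internal gaps, so the total weight of all chains is at most $2\kappa K\ell_k^{-s}$. These sets $G$ therefore contribute at most $\exp(2\kappa K\ell_k^{-s})-1$.

Otherwise let $m=|G|$. Some gap has length at least $K/m$, and $G$ is determined by the point following it and by the other $m-1$ gaps. These sets contribute at most $\sum_mK\kappa(K/m)^{-s}(\kappa\zeta)^{m-1}\le C\kappa K\ell_k^{-s}$. Hence
\begin{equation}\label{expm}
\E e^{\|D_k\|}\le\exp(C\kappa K\ell_k^{-s}),\qquad k\le k_* .
\end{equation}

By Jensen's inequality and translation invariance, $\P(u\in D_k)\le C\kappa\ell_k^{-s}$. With $\alpha$ defined for $k=k_*$, it follows that
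$$(\E\alpha(u)^2)^{1/2}\le\sum_j2^j(C\kappa\ell_j^{1-s})^{1/2}\le C\sqrt\kappa .$$
Since $K<Q_{k_*}\ell_{k_*}$ and $\sup_kQ_k\ell_k^{1-s}<\infty$, \eqref{expm} also gives $\E\|D_{k_*}\|^2\le C\kappa$.

If $D_{k_*}$ is empty, then $l^{(k_*)}$ is a ground state, and $l$ agrees with it on every block where $\alpha=0$. This proves the second assertion when $\kappa$ is small. In all cases Lemma~\ref{block} iii) gives, for $i\in B_u$ and $j\in B_v$,
$$|l_i-l_j|\le q+\alpha(u)+\alpha(v)+2\|D_{k_*}\| .$$
Therefore $\V(r)^{1/2}\le1+C\sqrt\kappa$, which proves the first assertion.\qed

\section{Upper bound}\label{sec3}

From now on constants may depend on $\beta$ and $U$. We use the discrete Pr\'ekopa--Leindler inequality of Klartag and Lehec \cite{kl}: if $f_1,\dots,f_4:\mz^n\to[0,\infty)$ satisfy
$$f_1(x)f_2(y)\le f_3\Big(\Big\lfloor\frac{x+y}2\Big\rfloor\Big)f_4\Big(\Big\lceil\frac{x+y}2\Big\rceil\Big)\qquad\text{for all }x,y,$$
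with roundings taken coordinatewise, then $\sum f_1\sum f_2\le\sum f_3\sum f_4$. For a periodic function $D$ let
$$\R(D)=\frac14\sum_{i<j}J(j-i)\big((D_j-D_i)^2-1\big)_+ .$$

\begin{lem}\label{pl}
If $F(\eta)-F(\eta')\le\beta\R(h-h')+c$ for all configurations $\eta,\eta'$, then $\log\E e^F\le\E F+c$.
\end{lem}

\begin{proof}
Encode a configuration by its counting function $x_i=\eta_1+\dots+\eta_i$. The two rounded midpoints $u,v$ of counting functions $x,y$ are again counting functions with $N$ particles. They satisfy $u+v=x+y$, and $v-u$ is the parity of $x-y$. By \eqref{quad} and the parallelogram identity, $H(x)+H(y)-H(u)-H(v)\ge\R(x-y)$. The inequality above then gives $\E e^F\,\E e^{-F}\le e^c$, and we conclude by Jensen's inequality.
\end{proof}

\begin{pro}\label{local}
The following bounds hold uniformly in $M$ and $N$.
\begin{itemize}
\item[i)] $\P\big(|h_x-h_y|>t\log(2+|x-y|)\big)\le Ce^{-ct^2}$.
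\item[ii)] $\log\E e^{t\Phi_I}\le C(|t|+t^2)\log(1+|I|)$ for $|I|\le M/2$.
\item[iii)] Consider $K$ disjoint intervals of length $R\ge2$ inside an interval of length $M/2$. The sum of the oscillations of $h$ on them exceeds $CK\log^2R$ with probability at most $e^{-K}$.
\item[iv)] For $2\le r\le M/2$ we have $\V(r)\le C\log r$ and $\Var\Phi_{(0,r]}=\pi^2\V(r)+O(1)$.
\end{itemize}
\end{pro}

\begin{proof}
Let $X(h)$ be the difference of the averages of $h$ over two disjoint intervals of length $\ell\le M/2$, at distance at most $\ell$. Since $J(d)\ge d^{-2}$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{one}
|X(D)|\le1+C\R(D)^{1/2},
\end{equation}
where only the pairs joining the two intervals are needed in $\R$. We have $\E X=0$ by translation invariance, so Lemma~\ref{pl} gives $\log\E e^{tX}\le|t|+Ct^2$. By dyadic telescoping, $h_x-h_y$ is a sum of $O(\log(2+|x-y|))$ such statistics with coefficients bounded by $1$. This proves i).

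For ii), \eqref{self} and the Cauchy--Schwarz inequality give $|\Phi_I(D)|\le\Sigma+2(\Sigma\R(D))^{1/2}$ with $\Sigma\le C\log(1+|I|)$, and we apply Lemma~\ref{pl}.

For iii), let $F$ be the sum of the oscillations. The same telescoping, with \eqref{one}, gives $F(D)\le\beta\R(D)+CK\log^2R$, since each pair of sites is used for a bounded number of intervals. By i) we have $\E F\le CK\log^2R$. We conclude by Lemma~\ref{pl} and Markov's inequality.

For iv), let $\nu$ be the spectral measure of $h$ on $(-\pi,\pi]\setminus\{0\}$, so that $\V(r)=\int4\sin^2(\xi r/2)\,d\nu(\xi)$. The bound $\E X^2\le C$ for adjacent intervals gives $\nu(1/\ell\le|\xi|\le\pi/\ell)\le C$. Hence $\V(r)\le C\log r$ and $\int|\xi|\,d\nu\le C$. The symbol of $A$ is $\sum_d4J(d)\sin^2(\xi d/2)=\pi|\xi|+O(\xi^2)$. Therefore
$$\Var\Phi_{(0,r]}=\int\big(\pi^2+O(|\xi|)\big)\,4\sin^2(\xi r/2)\,d\nu=\pi^2\V(r)+O(1).\qedhere$$
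\end{proof}

\section{Lower bound}\label{sec4}

\subsection{Preliminaries: a word displacement result}

Let $m\ge1$ and $k$ be integers such that $\ep:=k-m\rho_M$ satisfies $|\ep|\le2/3$. A site $b$ is \emph{removable} if the word $(\eta_{b+1},\dots,\eta_{b+m})$ contains exactly $k$ particles. This number of particles changes by at most one from $b$ to $b+1$. Consequently,
\begin{equation}\label{rem}
\text{if $[y,y+jm]$ contains no removable site, then }|h_{y+jm}-h_y|\ge j/3 .
\end{equation}
For $a+m\le b$, let $T_{a,b}$ be the bijection which moves the word in $(b,b+m]$ to $(a,a+m]$ and translates the letters in $(a,b]$ by $m$. We call $a$ and $b$ the \emph{cuts}. If $b$ is removable, the new height function satisfies
\begin{equation}\label{newh}
h'_{i+m}=h_i+\ep\quad\text{for }a\le i\le b,\qquad h'=h\quad\text{outside }(a,b+m)+M\mz .
\end{equation}
Let $\osc_x(d)=\max_{|y-x|\le d}|h_y-h_x|$. The next lemma is proved in the appendix.

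\begin{lem}\label{move}
If $b$ is removable and $b+m-a\le M/2$, then
$$H(T_{a,b}\eta)-H(\eta)=\ep\Phi_{(a,b]}+\ep^2\log(b-a)+O(E_a+E_b),$$
where $E_x=\sum_{d\ge1}\min(d,m)\,d^{-2}\big(1+\osc_x(d+2m)\big)^2$ and the constant does not depend on $m$.
\end{lem}

Now fix $m$ and $k$ such that $\ep_\infty=k-m\rho$ satisfies $|\ep_\infty|\le1/2$ and $\beta\ep_\infty^2<2$, and fix $0<\gamma<1-\beta\ep_\infty^2/2$. Choose $a$ uniformly in $[0,r)$ and $y$ uniformly in $[3r,4r)$, independently of each other and of $\eta$. Let $b$ be the first removable site in $[y,\infty)$, and let $\eta'=T_{a,b}\eta$. By \eqref{rem} and Proposition~\ref{local}, $b-y$ is tight, and we may ignore the event that it exceeds $\log r$. We show that the cuts cannot be located from $\eta'$.

\begin{lem}\label{decode}
Assign to each configuration a set $\mathcal L\subset\mz$ of at most $r^\gamma$ sites. Then the probability that $a$ and $y$ both belong to $\mathcal L(\eta')$ tends to $0$ as $r\to\infty$, uniformly in large $M\ge10r$.
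\end{lem}

\begin{proof}
By Proposition~\ref{local}, the variables $E_a$, $E_b$ and $\Phi_{(y,b]}$ are tight, and $\Var\Phi_{(a,y]}\le C\log r$. By Lemma~\ref{move}, with probability tending to $1$ we thus have $\P(\eta)\le r^{\beta\ep^2+o(1)}\P(\eta')$. Since $\eta$ is determined by $(\eta',a,b)$, the probability in question is at most
$$o(1)+r^{-2}\sum_{\eta'}|\mathcal L(\eta')|^2(1+\log r)\,r^{\beta\ep^2+o(1)}\P(\eta')=o(1).\qedhere$$
\end{proof}

\subsection{Proof of Theorem~\ref{th2}}

The upper bound is Proposition~\ref{local} iv).

\medskip\noindent{\it - Step 1: the variance.}
We may choose $m,k$ as above with $\ep_\infty>0$; when $\rho=p/q$ we take $\ep_\infty=1/q$. Fix an integer $B$ with $B^{\gamma/4}\ge4$, and let $j_*$ be the largest integer with $B^{j_*+1}\le r/2$. For each $j$, cut $\mz$ into nested \emph{$j$-cells} of length $B^j$. For a $j$-cell $c$, let $X_c$ be the difference of the averages of $h$ over its right and left neighbors, and let $v_j=\E X_c^2$.

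We call $c$ a \emph{jump} if $|X_c|>\ep/2$, while $|X_{c'}|\le\ep/2$ for all $j$-cells $c'$ whose index differs from that of $c$ by at least $2$ and at most $B$. A $(j+1)$-cell contains at most two $j$-cells which are jumps. Let $\mathcal L$ be the set of sites in $[0,4r)$ whose $j$-cell is a jump for all but at most $\gamma j_*/2$ values of $j\in\{1,\dots,j_*\}$. For $r$ large,
$$|\mathcal L|\le CB^2\,4^{j_*}B^{\gamma j_*/2}\le r^\gamma .$$

Let $c$ be the $j$-cell containing $a$ or $y$. By \eqref{newh}, passing from $\eta$ to $\eta'$ changes $X_c$ by $\pm\ep$ and leaves the above $X_{c'}$ unchanged, up to errors bounded by $C(m+b-y)B^{-j}$ times local oscillations of $h$. By Proposition~\ref{local} i) these errors tend to $0$ in probability as $j\to\infty$. Hence $c$ fails to be a jump of $\eta'$ with probability at most $Cv_j+o_j(1)$.

If $j_*^{-1}\sum_{j\le j_*}v_j$ were small enough, Markov's inequality would give $a,y\in\mathcal L(\eta')$ with probability at least $1/2$. This contradicts Lemma~\ref{decode}. Therefore
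\begin{align*}
c\log r\le\sum_{j\le j_*}v_j&\le C\int\sum_{j\le j_*}\min\Big(|\xi|B^j,\frac1{|\xi|B^j}\Big)^2d\nu\\
&\le C\int\min(1,\xi^2r^2)\,d\nu\le\frac Cr\sum_{t\le r}\V(t).
\end{align*}

\noindent{\it - Step 2: Bragg peaks.}
Suppose that a limit point has a Bragg peak at frequency $\omega$. The admissible values of $m$ include two coprime integers. If $\rho=p/q$, take $m=q$ with $\ep_\infty=0$, and any $m$ with $\ep_\infty=1/q$. If $\rho$ is irrational, take two large consecutive denominators of its continued fraction. We may therefore assume $e^{i\omega m}\ne1$.

Choose $\mathfrak a_0\ne0$ in the support of the law of $\mathfrak a$, and let $\sigma=|\mathfrak a_0||1-e^{i\omega m}|/3$. Let $\mathcal L$ be the set of $x\in[0,4r)$ with the following property. For all $L\in[L_0,r]$, the average in \eqref{bragg} taken over $(x-L,x]$ is within $\sigma$ of $\mathfrak a_0$ and the one over $(x,x+L]$ is within $\sigma$ of $e^{i\omega m}\mathfrak a_0$; or the same holds with the two sides exchanged. Two sites of the same type cannot be at a distance in $[L_0,r]$, so $|\mathcal L|\le CL_0$.

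Translation by $m$ multiplies these averages by $e^{i\omega m}$. By the ergodic theorem and the tightness of $b-y$, for $L_0$ large and all large $r$ the limit process satisfies
$$\P\big(a,y\in\mathcal L(\eta')\big)\ge\tfrac12\P(|\mathfrak a-\mathfrak a_0|<\sigma/2)>0 .$$
For fixed $r$ this event depends on finitely many sites. Its probability is thus bounded below along the subsequence of $M$, which contradicts Lemma~\ref{decode}.\qed

\section{Proof of Theorem~\ref{th3}}\label{sec5}

We write
$$n=\log r,\qquad Y=\Phi_{(0,r]},\qquad g(t)=\log\E e^{tY}-\frac{t^2n}\beta .$$
The law of $Y$ is symmetric, by reflection. We will prove that, uniformly for $0\le t\le n^{-0.45}$,
\begin{equation}\label{doubling}
g(t)\le C\log^7n\qquad\text{and}\qquad2g(t)\le g(2t)+o(1).
\end{equation}

These two bounds imply the theorem. Fix $x>0$ and let $t=x/\sqrt n$. We iterate the second inequality upwards until $2^jt$ is of order $n^{-0.45}$, which gives $g(t)\le o(1)+Cxn^{-0.05}\log^7n=o(1)$. We then iterate it downwards $j$ times, with $j$ fixed. Since $\E e^{tY}\ge1$ for all $t$, this gives $g(t)\ge-2^{-j}x^2/\beta-o(1)$. Thus $\E e^{xY/\sqrt n}\to e^{x^2/\beta}$ for all real $x$. This yields the Gaussian limit and $\Var Y\sim2n/\beta$, and Proposition~\ref{local} iv) gives the asymptotics of $\V$.

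\medskip\noindent{\it - Step 1: choice of the parameters.}
By Dirichlet's theorem there is $m_0\le 5n$ such that $m_0\rho$ is within $1/(4n)$ of an integer. By the Diophantine condition this distance is at least $cn^{1-\tau}$. Taking multiples of $m_0$, and using $|\rho_M-\rho|\le e^{-n}$, we find $m\le Cn^\tau$ and $k$ such that
$$\ep=k-m\rho_M\in[t/\beta,\,t/\beta+1/n].$$
Let $R=\lceil n^{\tau+7}\rceil$ and $L=\lceil\exp(n^{0.1})\rceil$. Call a site $x$ \emph{good} if $\osc_x(R)\le\log^3n$. Let $\mathcal A(\eta)$ be the set of good sites in $[L,2L]$, and $\mathcal B(\eta)$ the set of good removable sites in $[r-2L,r-L]$. Let $\mathcal G$ be the event that
\begin{itemize}
\item[a)] $|h_x-h_0|\le n\log^2(2+|x|)$ for all $x\in\mz$;
\item[b)] $|\Phi_{(0,a]}|\le n^{0.4}$ and $|\Phi_{(b,r]}|\le n^{0.4}$ for all $a\in[L,2L]$ and $b\in[r-2L,r-L]$;
\item[c)] $|\mathcal A|\ge L/(10R)$ and $|\mathcal B|\ge L/(10R)$.
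\end{itemize}
By Proposition~\ref{local} i) and ii), a) and b) fail with probability at most $\exp(-cn^{0.7})$. For c), cut each of the two windows into intervals of length $4R$. By Proposition~\ref{local} iii), except with probability $e^{-cL/R}$, half of these intervals have oscillation at most $\log^3n$. The middle half of such an interval consists of good sites, and it contains a removable site by \eqref{rem}.

Hence $\P(\mathcal G^c)\le\exp(-cn^{0.7})$. By Proposition~\ref{local} ii) and the Cauchy--Schwarz inequality,
\begin{equation}\label{restr}
\E[\mathbf 1_{\mathcal G}e^{t'Y}]=(1+o(1))\,\E e^{t'Y}\qquad\text{for }|t'|\le Cn^{-0.45}.
\end{equation}

The following lemma is proved in the appendix.

\begin{lem}\label{two}
i) If $\eta\in\mathcal G$, $a\in\mathcal A$ and $b\in\mathcal B$, then
$$H(T_{a,b}\eta)-H(\eta)=\ep Y(\eta)+\ep^2n+O(\log^7n),\qquad Y(T_{a,b}\eta)=Y(\eta)+2\ep n+o(1).$$
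ii) Let $\eta_0$ satisfy $|h_x-h_0|\le Cn\log^2(r+|x|)$ for all $x$. Let $a_1,a_2<b_1,b_2$ be sites of $[0,r-m]$ at mutual distances at least $3R$, with $b_1$ and $b_2$ removable. Let $\eta_2$ be obtained by moving the word at $b_1$ to $a_1$, let $\eta_1$ be obtained by moving the word at $b_2$ to $a_2$, and let $\eta'$ be obtained by moving both. Then
$$H(\eta')+H(\eta_0)-H(\eta_1)-H(\eta_2)\le2\ep^2n+o(1).$$
\end{lem}

\noindent{\it - Step 2: the first inequality in \eqref{doubling}.}
Each $T_{a,b}$ is a bijection, so by c),
$$\sum_{\eta\in\mathcal G}\frac1{|\mathcal A||\mathcal B|}\sum_{a\in\mathcal A,\,b\in\mathcal B}\P(T_{a,b}\eta)\le CR^2 .$$
By Lemma~\ref{two} i), \eqref{restr} and the symmetry of $Y$, this gives
\begin{equation}\label{U}
\E e^{\beta\ep Y}\le\exp(\beta\ep^2n+C\log^7n).
\end{equation}
The Laplace transform of $Y$ is nondecreasing on $[0,\infty)$, and $\beta\ep^2n=t^2n/\beta+o(1)$. Hence $g(t)\le C\log^7n$.

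\medskip\noindent{\it - Step 3: a second moment bound.}
Let $\mu$ be the image of $\mathbf 1_{\mathcal G}\P$ under the random map $\eta\mapsto T_{a,b}\eta$, where $(a,b)$ is uniform in $\mathcal A\times\mathcal B$. We claim that
\begin{equation}\label{L2}
\sum_{\eta'}\frac{\mu(\eta')^2}{\P(\eta')}\le(1+o(1))\,e^{2\beta\ep^2n}.
\end{equation}
The left-hand side is the sum of
\begin{equation}\label{term}
\frac{\P(\eta_1)\P(\eta_2)}{\P(\eta')}\prod_{i=1,2}\frac1{|\mathcal A(\eta_i)||\mathcal B(\eta_i)|}
\end{equation}
over all $\eta_i\in\mathcal G$, $a_i\in\mathcal A(\eta_i)$, $b_i\in\mathcal B(\eta_i)$ such that $T_{a_1,b_1}\eta_1=T_{a_2,b_2}\eta_2=\eta'$.

Consider first the terms with $|a_1-a_2|\le5R$ or $|b_1-b_2|\le5R$. Given $(\eta_1,a_1,b_1)$, there are at most $CRL$ of them. By Lemma~\ref{two} i) we have $Y(\eta_2)=Y(\eta_1)+o(1)$, and so
$$\P(\eta_2)/\P(\eta')\le\exp\big(\beta\ep Y(\eta_1)+\beta\ep^2n+C\log^7n\big).$$
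By c) and \eqref{U}, these terms contribute at most $CR^3L^{-1}\exp(2\beta\ep^2n+C\log^7n)=o(e^{2\beta\ep^2n})$.

For the remaining terms, let $\eta_0$ be obtained from $\eta'$ by moving both words back. The four cuts become sites $a_i',b_i'$ of $\eta_0$, with $|a_i'-a_i|\le m$ and $|b_i'-b_i|\le m$. The data $(\eta_0,a_1',b_1',a_2',b_2')$ determine the term. By Lemma~\ref{two} ii),
$$\frac{\P(\eta_1)\P(\eta_2)}{\P(\eta')}\le\P(\eta_0)\,e^{2\beta\ep^2n+o(1)}.$$
Being good or removable depends only on the letters within distance $R$, and the cuts are well separated. Hence $a_i'\in\mathcal A^+(\eta_0)$ and $b_i'\in\mathcal B^+(\eta_0)$, where $\mathcal A^+$ and $\mathcal B^+$ are defined like $\mathcal A$ and $\mathcal B$ with the windows enlarged by $m$. For the same reason, and by c),
$$|\mathcal A^+(\eta_0)|\le|\mathcal A(\eta_i)|+CR\le(1+o(1))|\mathcal A(\eta_i)|,$$
and likewise for $\mathcal B$. The sum over the four sites therefore cancels the product in \eqref{term}, up to a factor $1+o(1)$. Summing over $\eta_0$ proves \eqref{L2}.

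\medskip\noindent{\it - Step 4: conclusion.}
By Lemma~\ref{two} i) and \eqref{restr},
$$\sum_{\eta'}\mu(\eta')e^{tY(\eta')}=e^{2t\ep n+o(1)}\,\E e^{tY}.$$
The Cauchy--Schwarz inequality and \eqref{L2} then give
$$2\log\E e^{tY}+4t\ep n\le\log\E e^{2tY}+2\beta\ep^2n+o(1).$$
Since $4t\ep n-2\beta\ep^2n=2t^2n/\beta+o(1)$, this is the second inequality in \eqref{doubling}.\qed

\section{Appendix}

\subsection{Proof of the splitting formula (Lemma~\ref{split})}

Expanding the squares, the right-hand side of \eqref{quad} equals $\frac12\sum_{i,j=1}^MW(i-j)(\eta_i-\rho_M)(\eta_j-\rho_M)$, where
$$W(u)=\sum_{d\ge1}J(d)\Big(\sum_{n\in\mz}(d-|u+nM|)_+-\frac{d^2}M\Big).$$
For $2\le u\le M-2$, the second difference of $W$ at $u$ is $\sum_nJ(|u+nM|)$. By the product formula for the sine, this is also the second difference of the pair potential in $H$. Both potentials are symmetric under $u\mapsto M-u$, so they differ by a constant on $\{1,\dots,M-1\}$. Since $\eta_i^2=\eta_i$ and $N$ is fixed, \eqref{quad} follows.

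Now let $\rho_M=p/q$ and $q\nmid d$. Then $z=h_{i+d}-h_i$ lies in $\mz+a$, with $a\in(0,1)$ depending only on $d$. We have $z^2=(z-a)(z-a+1)+(2a-1)z+a(1-a)$. The first term is $\psi(qz)$, and the second sums to zero over $i$. If $q\mid d$ then $z^2=\psi(qz)$. This proves \eqref{ff}.\qed

\subsection{Proof of Lemma~\ref{move}}

We follow the sites under $T_{a,b}$. Those of $S=(a,b]$ move by $m$ and their heights increase by $\ep$. Those of the word move rigidly, and the others are unchanged. A pair of sites of the same class makes the same contribution to \eqref{quad} before and after.

Both before and after, at most $2\min(d,m)$ pairs at distance $d$ have exactly one site in the word. Their height differences are at most $C(1+\osc_a(d+2m)+\osc_b(d+2m))$, so they contribute $O(E_a+E_b)$.

For the remaining pairs, which have exactly one site in $S$, the distance $d$ becomes $d'=d\pm m$ and the height difference changes by $\pm\ep$. If we keep $J(d)$ in place of $J(d')$, the total change is $\ep\Phi_S+\frac12\ep^2\langle\mathbf 1_S,A\mathbf 1_S\rangle+O(E_a+E_b)$, and we use \eqref{self}. It remains to bound the effect of $J(d')-J(d)$. Each of these pairs straddles a cut, and there are at most $2t$ of them with $d=t$, and at most $2t$ with $d'=t$. We use $|J(d')-J(d)|\le Cm/d^3$ when $\min(d,d')>2m$, and $|J(d')-J(d)|\le J(d)+J(d')$ otherwise. The error is again $O(E_a+E_b)$.\qed

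\subsection{Proof of Lemma~\ref{two}}

i) For a good site $x\in[0,r]$, the terms of $E_x$ with $d+2m\le R$ sum to $O(\log^7n)$. By a), the other terms sum to $O(mn^6/R)=o(1)$. By b), $\ep\Phi_{(a,b]}=\ep Y+o(1)$. The first formula thus follows from Lemma~\ref{move}.

For the second, write $Y=\sum_i\phi_i(h_i-h_0)$ with $\phi=A\mathbf 1_{(0,r]}$. Let $d_i=\min(i,r-i)$. On $(a,b+m]$ we have
$$\phi_i=\frac1i+\frac1{r-i}+O\Big(\frac1{d_i^2}+\frac1r\Big),\qquad|\phi_{i+1}-\phi_i|\le\frac C{d_i^2}.$$
By \eqref{newh} and a), $Y$ changes by
$$\ep\sum_{a<i\le b}\phi_i+O(mn^3/L)=2\ep n+O(\ep\log L)+o(1)=2\ep n+o(1).$$

ii) Let $s_1,s_2\in\{0,1\}$ indicate which words have been moved, and let $\chi_1,\chi_2$ be the indicator functions of $(a_1,b_1]$ and $(a_2,b_2]$, extended periodically. We must bound the mixed difference of $H$ in $(s_1,s_2)$.

Consider a pair $i<j$ outside the two words, with distance $d$ and height difference $z$ in $\eta_0$. Put $\delta_e=\chi_e(j)-\chi_e(i)$ for $e=1,2$, and $x=s_1\delta_1+s_2\delta_2$. The pair contributes $\frac12J(d+mx)(z+\ep x)^2$ to $H$. Its mixed difference vanishes unless $\delta_1\delta_2\neq0$. In that case the pair straddles two cuts, so $d\ge R$, and the mixed difference is
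$$\ep^2\delta_1\delta_2J(d)+O\big(m(1+z^2)/d^3\big).$$
There are $O(d)$ such pairs at distance $d$, and they satisfy $|z|\le Cn\log^2(r+d)$. The errors therefore sum to $O(mn^6/R)=o(1)$.

Next consider a pair with a site in the first word, and fix $s_1$. Its contribution depends on $s_2$ only if the other site belongs to the second word or is separated from the first by $a_2$ or $b_2$. The distance is then at least $R$. There are $O(m)$ such pairs at each distance, so they contribute $O(mn^6/R)$ as well. The same holds with the two words exchanged.

The mixed difference of $H$ is thus $\ep^2\langle\chi_1,A\chi_2\rangle+o(1)$. By \eqref{self} and the Cauchy--Schwarz inequality, this is at most $2\ep^2n+o(1)$.\qed

\end{document}
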